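\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\IKM}{\mathbf{IKM}}
\DeclareMathOperator{\R}{Re}
\DeclareMathOperator{\I}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\N}{N}
\newcommand{\one}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\bp}{\bar{\mathfrak p}}
\newcommand{\bo}{\bar\omega}
\newcommand{\cT}{\mathcal T}\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\eor}{\hfill$\square$}
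\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Vacuum determinants and modular $L$-values]{Lattice sums and the conjectures of\\
Broadhurst--Mellit and Rodr\'iguez-Villegas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the two conjectures of Rodr\'iguez-Villegas that express the Mahler measures of
$1+x_1+\dots+x_4$ and $1+x_1+\dots+x_5$ as non-critical $L$-values of cusp forms. Through
Zhou's Wro\'nskian factorizations, this also proves the conjectural evaluations of two
determinants of Bessel moments due to Broadhurst and Mellit. The first Mahler measure is
identified with a double lattice sum at a point of complex multiplication, which we evaluate
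using eight ideal tetrahedra over $\mathbb Q(\sqrt{-15})$. The second is reduced to a
Rankin--Selberg integral by a triple lattice sum.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Many Feynman diagrams in two space-time dimensions are Bessel moments
\[
\IKM(a,b;n):=\int_0^\infty[I_0(t)]^a[K_0(t)]^bt^n\,dt ,
\]
with the vacuum diagrams corresponding to $a=0$ \cite{BBBG,Broadhurst}. The vacuum diagrams
$\IKM(0,3;1)$ and $\IKM(0,4;1)$ are elementary multiples of $\mu_3$ and $\mu_4$, where
\[
\mu_n:=m(1+x_1+\dots+x_{n-1})
=\int_{[0,1]^{n-1}}\log\big|1+e^{2\pi it_1}+\dots+e^{2\pi it_{n-1}}\big|\,dt_1\cdots dt_{n-1}
\]
is a logarithmic Mahler measure. Both $\mu_3$ and $\mu_4=7\zeta(3)/(2\pi^2)$ were evaluated by
Smyth (see \cite{Smyth} and \cite[\S2]{SZ}). For five and six Bessel factors, numerical
experiments point to the $L$-functions of the newforms
\[
f_{3,15}(\tau)=[\eta(3\tau)\eta(5\tau)]^3+[\eta(\tau)\eta(15\tau)]^3,\qquad
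f_{4,6}(\tau)=[\eta(\tau)\eta(2\tau)\eta(3\tau)\eta(6\tau)]^2 ,
\]
where $\eta$ is the Dedekind eta function.

\begin{conjecture}[Broadhurst--Mellit {\cite{BM}, \cite[(101), (114)]{Broadhurst}}]\label{conj:BM}
One has
\begin{align*}
\det\check{\mathbf M}_2&:=\det\begin{pmatrix}\IKM(0,5;1)&\IKM(0,5;3)\\ \IKM(2,3;1)&\IKM(2,3;3)\end{pmatrix}
=\frac{45}{8\pi^2}L(f_{3,15},4),\\
\det\check{\mathbf N}_2&:=\det\begin{pmatrix}\IKM(0,6;1)&\IKM(0,6;3)\\ \IKM(2,4;1)&\IKM(2,4;3)\end{pmatrix}
=\frac{27}{4\pi^2}L(f_{4,6},5).
\end{align*}
\end{conjecture}

\begin{conjecture}[Rodr\'iguez-Villegas {\cite[\S8]{BLRVD}}]\label{conj:RV}
One has
\[
\mu_5=6\Big(\frac{\sqrt{15}}{2\pi}\Big)^5L(f_{3,15},4),\qquad
\mu_6=3\Big(\frac{\sqrt6}{\pi}\Big)^6L(f_{4,6},5).
\]
\end{conjecture}

Zhou \cite[Theorem 1.3]{Zhou} proved that
\begin{equation}\label{eq:Zhou}
\det\check{\mathbf M}_2=\frac{2\pi^3}{15\sqrt{15}}\,\mu_5,\qquad
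\det\check{\mathbf N}_2=\frac{\pi^4}{96}\,\mu_6 .
\end{equation}
This makes the two conjectures equivalent, but it evaluates neither side. Shinder and Vlasenko
\cite{SV} expressed $\mu_5$ through double $L$-values of meromorphic modular forms. Straub and
Zudilin \cite{SZ} reduced $\mu_5$ and $\mu_6$ to modular integrals, and these are our starting
point. The later work on quadratic relations among Bessel moments \cite{FSY,ZhouQ} bears on
critical $L$-values, whereas the two values above are not critical. To our knowledge, none of the
four formulae has been proved before.

\begin{theorem}[Mahler measures and vacuum determinants as $L$-values]\label{thm:main}
We have
\[
m(1+x_1+\dots+x_4)=\frac{675\sqrt{15}}{16\pi^5}L(f_{3,15},4),\qquad
m(1+x_1+\dots+x_5)=\frac{648}{\pi^6}L(f_{4,6},5).
\]
Consequently, Conjectures \ref{conj:BM} and \ref{conj:RV} both hold.
\end{theorem}

The last assertion follows from the two evaluations and \eqref{eq:Zhou}. The evaluations
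themselves do not use \eqref{eq:Zhou}, nor any numerical approximation.

Our arguments draw on several earlier ideas. Differentiating multiple lattice sums by raising
operators is standard for modular graph functions and real-analytic modular forms
\cite{DGV,Brown}. The link between ideal triangles in Bianchi threefolds and elliptic
polylogarithms of depth two is due to Goncharov \cite{Goncharov} (see also Malkin \cite{Malkin}).
Summing a cocycle of rational functions over a lattice follows Sczech \cite{Sczech}. Pairing a
regulator form with a cusp form and then unfolding is Beilinson's method \cite{Beilinson}. The
closest precedent for our treatment of $\mu_6$ is the work of Brunault and Zudilin \cite{BZ}, who
reduced certain triple integrals of weight two Eisenstein series to $L$-values by a different
technique.

The paper is organized as follows. In \S\ref{sec:lattice}, we fix conventions for lattice sums. In
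\S\ref{sec:five}, we express $\mu_5$ as a double lattice sum, which we evaluate in \S\ref{sec:CM}.
In \S\ref{sec:six}, which is independent of \S\S\ref{sec:five}--\ref{sec:CM}, we evaluate $\mu_6$.

\section{Lattice sums and random walks}\label{sec:lattice}

\subsection{Eisenstein series and raising operators}
Write $\tau=x+iy$ with $y>0$, and put $q=e^{2\pi i\tau}$, $\eta_d=\eta(d\tau)$ and
$\Lambda=\mathbb Z\tau+\mathbb Z$. Lattice points are written $z=m\tau+n$ or $z_j=m_j\tau+n_j$. We
call $z$ \emph{odd} or \emph{even} according to the parity of $m$.

A function $R(z_1,\dots,z_d)$ has \emph{type} $(a,b)$ if
$R(\lambda v)=\lambda^{-a}\bar\lambda^{-b}R(v)$. Put
\[
\nabla=\sum_j\bar z_j\frac{\partial}{\partial z_j},\qquad
\bar\nabla=\sum_jz_j\frac{\partial}{\partial\bar z_j}.
\]
Since $\partial z/\partial\tau=(z-\bar z)/(2iy)$, Euler's identity gives, for fixed $(m_j,n_j)$,
\begin{equation}\label{eq:nabla}
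\begin{gathered}
\nabla R=-(2iy\partial_\tau+a)R,\qquad \bar\nabla R=(2iy\partial_{\bar\tau}-b)R,\\
(\nabla+\bar\nabla)R=-(2y\partial_y+a+b)R .
\end{gathered}
\end{equation}
We use the same formulae to apply $\nabla$ and $\bar\nabla$ to sums of type $(a,b)$.

For a periodic function $\phi$ on $\Lambda$, set
\[
E_{a,b}[\phi]=\sum_{z\in\Lambda\smallsetminus\{0\}}\frac{\phi(z)}{z^a\bar z^b}.
\]
When $a+b=2$, we require $\phi$ to have mean zero, and we sum over expanding discs. Grouping the
terms into period cells shows that the limit exists. It does not depend on the centre of the discs,
since moving the centre of a disc of radius $\rho$ affects $O(\rho)$ terms of size $O(\rho^{-2})$.
We recall the formulae of Lipschitz and Kronecker:
\begin{align}
E_{k,0}[\phi]&=\frac{2(-2\pi i)^k}{(k-1)!}\sum_{m,n\ge1}\phi(m)n^{k-1}q^{mn},\label{eq:Lip}\\
E_{1,1}\Big[\sum_dc_d\,d\,\one_{d\mid m}\Big]&=-\frac{2\pi}y\sum_dc_d\log\big(d\,|\eta_d|^2\big).\label{eq:Kro}
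\end{align}
In \eqref{eq:Lip}, $k\ge3$, and $\phi$ depends only on $m$, with $\phi(0)=0$ and
$\phi(-m)=(-1)^k\phi(m)$. In \eqref{eq:Kro}, the sums are finite and $\sum_dc_d=0$.

\begin{lemma}[Power counting]\label{lem:count}
Let $l_1,\dots,l_k$ be non-zero linear forms on $\mathbb C^d$ with integer coefficients, and let
$a_1,\dots,a_k\ge0$. Suppose that every subspace $W\ne0$ cut out by some (possibly none) of the
$l_j$ satisfies $\sum_{l_j|_W\ne0}a_j>2\dim W$. Then the sum of $\prod_j|l_j(v)|^{-a_j}$, over the
$v\in\Lambda^d$ at which no $l_j$ vanishes, converges.
\end{lemma}

\begin{proof}
Order the forms by their absolute values at $v$, and extract a basis $w_1,\dots,w_d$ greedily, so
that $|w_1|\le\dots\le|w_d|$. A form outside the span of $w_1,\dots,w_{i-1}$ has absolute value at
least $|w_i|$. Hence the summand is at most $\prod|w_i|^{-b_i}$, where
$b_i+\dots+b_d>2(d-i+1)$ for every $i$. Now sum over $w_d,\dots,w_1\in\Lambda\smallsetminus\{0\}$,
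in this order.
\end{proof}

Such sums converge locally uniformly in $\tau$, and they stay bounded on the standard fundamental
domain of $SL_2(\mathbb Z)$, where $|m\tau+n|\gg|mi+n|$. Also $|\partial_\tau z|\le|z|/y$. This
justifies termwise differentiation of the absolutely convergent series below.

\subsection{Densities of short walks}
Let $p_n(r)$ be the density of the distance from the origin after $n$ unit steps in independent,
uniformly distributed directions in the plane. Then $\mu_n=\int_0^np_n(r)\log r\,dr$. Splitting a
walk into $4+1$ or $3+3$ steps and applying Jensen's formula, one gets \cite[\S4]{SZ}
\begin{equation}\label{eq:Jensen}
\mu_5=\mu_4-\int_0^1p_4(r)\log r\,dr,\qquad
\mu_6=2\int_0^3p_3(r)\int_r^3p_3(r')\log r'\,dr'\,dr .
\end{equation}

\section{A double lattice sum for $\mu_5$}\label{sec:five}

Throughout this section, $\tau=-\frac12+iy$. In \S\ref{subsec:ODE}, we derive a differential
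equation in $y$ for two double lattice sums. In \S\ref{subsec:mu5}, we integrate it from $y=\infty$
down to $y_0=\sqrt{15}/6$.

\subsection{A first-order differential equation}\label{subsec:ODE}
On the plane $z_1+z_2+z_3=0$, put $e_j=|z_j|^{-2}$, $g_j=z_j^{-2}$ and
\begin{equation}\label{eq:T}
T=(z_1\bar z_2-\bar z_1z_2)e_1e_2e_3,\qquad
\cT(z_1,z_2,z_3)=T\cdot\Big(\frac1{z_1^2}+\frac1{z_2z_3}\Big).
\end{equation}
The function $T$ is alternating and purely imaginary. The function $\cT$ has type $(4,2)$, and it
changes sign when $z_2$ and $z_3$ are exchanged. As the two largest of the $|z_j|$ are comparable,
\begin{equation}\label{eq:bound}
|\cT|\ll|z_1z_2|^{-3}+|z_2z_3|^{-3}+|z_3z_1|^{-3}.
\end{equation}
The same bound holds for $|z_1|^{-4}|\theta(z_2)-\theta(z_3)|$ when $\theta(z)$ is $|z|^{-2}$,
$z^{-2}$ or $\bar z^{-2}$.

\begin{lemma}[Splitting into products]\label{lem:split}
Put $\cT'=\cT-g_1e_1(e_2-e_3)$, $h_j=g_j-\bar g_j$ and
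$w_{ij}=z_i^{-3}z_j^{-1}e_j-z_i^{-1}e_iz_j^{-3}$. Then
\begin{equation}\label{eq:split}
\R(\nabla+\bar\nabla)\cT'
=\R\big[6g_1^2(e_2-e_3)-2g_1e_1(h_2-h_3)-2(w_{12}-w_{23}+w_{31})\big].
\end{equation}
\end{lemma}

\begin{proof}
With $a_{ij}=1/(z_iz_j)$, we have $a_{12}+a_{23}+a_{31}=0$ and
$T=a_{12}\bar a_{23}-a_{23}\bar a_{12}$. Let $\partial=\partial_{z_1}-\partial_{z_2}$ and
$\partial'=\partial_{z_1}-\partial_{z_3}$. Since $\partial\partial'a_{12}=a_{12}(2g_1-a_{12})$ and
$\partial\partial'a_{23}=a_{23}^2$, we find
\[
\cT-\partial\partial'T=g_1(a_{31}\bar a_{23}-a_{23}\bar a_{12})=g_1e_1(e_2-e_3).
\]
Thus $\cT'=\partial\partial'T$. Next, $\nabla$ kills $z_1\bar z_2-\bar z_1z_2$, so that
\[
\nabla T=-T\sum_j\frac{\bar z_j}{z_j}=\sum_{\rm cyc}(g_1e_2-e_1g_2),\qquad
\bar\nabla T=-\overline{\nabla T}.
\]
The operator $\nabla$ commutes with $\partial$ and $\partial'$, whereas
$\bar\nabla\partial\partial'T=\partial\partial'\bar\nabla T-(\bar\partial\partial'+\partial\bar\partial')T$.
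The last term is purely imaginary. Finally, $\partial\partial'$ sends $u(z_1)v(z_j)$ to $u''v-u'v'$
for $j=2,3$, and it sends $u(z_2)v(z_3)$ to $u'v'$, where primes denote holomorphic derivatives.
Applying this to $\nabla T+\bar\nabla T$ gives \eqref{eq:split}.
\end{proof}

\begin{definition}\label{def:F}
Let $\Lambda_0=\Lambda$, $\Lambda_1=3\mathbb Z\tau+\mathbb Z$ and $\Lambda_2=3\Lambda$. For
$k\in\{0,1\}$, put $\delta_j=\one_{\Lambda_{k+1}}(z_j)$ and
\[
\Phi=1+3\delta_1-3\delta_2-3\delta_3+18\delta_1\delta_2\delta_3,\qquad
F_k=\sum_{\substack{z_1,z_2,z_3\in\Lambda_k\smallsetminus\{0\}\\z_1+z_2+z_3=0}}(-1)^{m_3}\,\Phi\,\cT .
\]
We also set $\alpha_k=\one_{m\text{ odd}}(\one_{\Lambda_k}-9\cdot\one_{\Lambda_{k+1}})$ and
$\beta_k=(-1)^m(\one_{\Lambda_k}+3\cdot\one_{\Lambda_{k+1}})$.\eor
\end{definition}

Complex conjugation preserves each $\Lambda_k$ and the parity of $m$. So $F_k$,
$E_{a,b}[\alpha_k]$ and $E_{a,b}[\beta_k]$ are real. Exchanging $z_2$ and $z_3$ shows that
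$F_k=\Sigma[\cT]$, where $\Sigma[R]:=2\sum\Phi R$, and this sum is restricted to odd $z_1,z_2$ and
non-zero $z_3$ in $\Lambda_k$.

\begin{proposition}[Differential equation for $F_k$]\label{prop:ODE}
For $k\in\{0,1\}$, we have
\[
\frac{d}{dy}\Big\{y^3\big(F_k-E_{3,1}[\alpha_k]E_{1,1}[\beta_k]\big)\Big\}
=-3y^2E_{4,0}[\alpha_k]E_{1,1}[\beta_k].
\]
\end{proposition}

\begin{proof}
We drop the index $k$. Fix an odd $z_1$. By inspection of the classes in
$\Lambda_k/\Lambda_{k+1}\cong\mathbb Z/3$, the even part of $z\mapsto\Phi(z_1,z,-z_1-z)$ is
$-\frac12(1-9\delta_1)(1+3\cdot\one_{\Lambda_{k+1}}(z))$, and $\Phi(z_1,-z_1,0)=-2(1-9\delta_1)$.
Let $\theta(z)$ be $|z|^{-2}$ or $z^{-2}-\bar z^{-2}$. Summing over discs, and using the symmetry
of $\Phi$ in $z_2$ and $z_3$, we obtain
\begin{equation}\label{eq:inner}
2\sum_{\substack{z_2\text{ odd}\\ z_2\ne-z_1}}\Phi\cdot[\theta(z_2)-\theta(z_3)]
=\alpha(z_1)\Big[\sum_{z\ne0}\beta(z)\theta(z)+4\theta(z_1)\Big].
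\end{equation}
The last term accounts for the omission of $z_2=-z_1$. For $\theta=z^{-2}-\bar z^{-2}$, the sum on
the right vanishes, because $E_{2,0}[\beta]$ is real. Taking $\theta=|z|^{-2}$ gives
\begin{equation}\label{eq:Fprime}
F-E_{3,1}[\alpha]E_{1,1}[\beta]=\Sigma[\cT']+4E_{4,2}[\alpha].
\end{equation}

We claim that $\Sigma[w_{12}-w_{23}+w_{31}]=0$. Each $w_{ij}$ is absolutely summable, antisymmetric,
and odd in each of its two variables. Also $w_{12}=0$ when $z_2=-z_1$, so these pairs may be
included. If $(i,j,l)$ is a permutation of $(1,2,3)$, the only term of $\Phi$ that is not even in
$z_i$ and in $z_j$ is the one with $\delta_l$. Its contribution to $\Sigma[w_{12}]$ vanishes on
exchanging $z_1$ and $z_2$. Its contributions to $\Sigma[w_{23}]$ and to $\Sigma[w_{31}]$ both equal
$6\sum w(z,z')$, summed over odd $z$ and non-zero even $z'$ with $z+z'\in\Lambda_{k+1}$. This
proves the claim.

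Now \eqref{eq:split} and \eqref{eq:inner} give
\[
\R(\nabla+\bar\nabla)\Sigma[\cT']
=6E_{4,0}[\alpha]E_{1,1}[\beta]+24E_{5,1}[\alpha]-8\big(E_{5,1}[\alpha]-E_{3,3}[\alpha]\big),
\]
while $(\nabla+\bar\nabla)4E_{4,2}[\alpha]=-16E_{5,1}[\alpha]-8E_{3,3}[\alpha]$. By
\eqref{eq:nabla}, the operator $-(2y\partial_y+6)$ therefore sends \eqref{eq:Fprime} to
$6E_{4,0}[\alpha]E_{1,1}[\beta]$.
\end{proof}

\subsection{Reduction to $\mu_5$}\label{subsec:mu5}
Put $r=8|\eta_2\eta_6/(\eta_1\eta_3)|^3$. We use the following parametrization, from the end of
\cite[\S4]{BSWZ} (see also \cite[\S6]{SZ}). As $y$ decreases from $\infty$ to $y_0$, the number $r$
increases from $0$ to $1$, and
\[
p_4(r)=\frac{12y}\pi|\eta_1\eta_2\eta_3\eta_6| .
\]
In the space of modular forms of weight $4$ on $\Gamma_0(6)$, we have
\[
\frac{(\eta_2\eta_6)^4}{(\eta_1\eta_3)^2}\;q\frac{d}{dq}\log\Big(\frac{\eta_2\eta_6}{\eta_1\eta_3}\Big)^6
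=\frac{3}{16\pi^4}E_{4,0}[\alpha_0],
\]
since both sides begin with $q+8q^2+19q^3+64q^4$, which reaches the Sturm bound. As $q<0$, it
follows that $p_4(r)\,dr=18\pi^{-4}yE_{4,0}[\alpha_0]\,dy$. Moreover, \eqref{eq:Kro} gives
\begin{equation}\label{eq:logr}
E_{1,1}[\beta_0]=-\frac{4\pi}{3y}\log r .
\end{equation}
Hence \eqref{eq:Jensen} becomes
\begin{equation}\label{eq:mu5int}
-3\int_{y_0}^\infty y^2E_{4,0}[\alpha_0]E_{1,1}[\beta_0]\,dy=\frac{2\pi^5}9(\mu_5-\mu_4).
\end{equation}

\begin{proposition}[$\mu_5$ as a lattice sum]\label{prop:mu5}
At $y=y_0$, we have
\[
F_1-\frac{F_0}{27}=\frac{32\pi^5}{135\sqrt{15}}\,\mu_5 .
\]
\end{proposition}

\begin{proof}
We first find the limit of $y^3F_k=y^3\Sigma[\cT]$ as $y\to\infty$. By \eqref{eq:bound}, the terms
of $\Sigma[\cT]$ with $m_3\ne0$ contribute $O(y^{-4})$. In the remaining terms, $z_3=n$ is a
non-zero integer, $z_1=z$ has $m$ odd, and
\[
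\cT=\frac{2imy}{|z|^2|z+n|^2}\Big(\frac1{n^2(z+n)}-\frac1{nz^2}\Big).
\]
We have $\sum_{n\neq0}|n|^{-1}|z+n|^{-2}\ll(my)^{-2}\log(2+|z|)$, so the second part contributes
$O(y^{-4}\log y)$. For fixed $m$ and $n$, the sum of the first part over $\R z$ is
$O(n^{-2}|my|^{-3})$ uniformly, and it is a Riemann sum for
\[
\frac1{n^2|my|^3}\int_{-\infty}^\infty\frac{2i\,dt}{(t+i)^3(t-i)^2}=\frac{3\pi}{4n^2|my|^3}.
\]
The mean of $\Phi$ over $\R z$ is $-2(1-9\cdot\one_{3\mid m})$ for $k=0$. For $k=1$, where
$3\mid m$, it is $1+3\cdot\one_{3\mid n}$. Dominated convergence gives
\[
\lim_{y\to\infty}y^3F_0=-\frac{7\pi^3}6\zeta(3)=-27\lim_{y\to\infty}y^3F_1 .
\]
Similarly, $\int_{\mathbb R}(t+i)^{-3}(t-i)^{-1}dt=-\pi/4$ gives
$y^3E_{3,1}[\alpha_0]\to-\frac{7\pi}{24}\zeta(3)$, and \eqref{eq:logr} gives
$E_{1,1}[\beta_0]\to\frac{4\pi^2}3$. Thus
\[
\lim_{y\to\infty}y^3\big(F_0-E_{3,1}[\alpha_0]E_{1,1}[\beta_0]\big)=-\frac{7\pi^3}9\zeta(3)=-\frac{2\pi^5}9\mu_4 .
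\]
At $y_0$ we have $r=1$, so $E_{1,1}[\beta_0]=0$. Proposition \ref{prop:ODE} and \eqref{eq:mu5int}
now yield $y_0^3F_0=-\frac{2\pi^5}9\mu_5$.

Because $\Lambda_2=3\Lambda_0$, we have $E_{a,b}[\alpha_1]=-\frac19E_{a,b}[\alpha_0]$ for $a+b=4$,
and $E_{1,1}[\beta_1]=\frac13E_{1,1}[\beta_0]$. So the same argument gives $F_1=-F_0/27$. It
remains to insert $y_0^3=5\sqrt{15}/72$.
\end{proof}

\section{Evaluation of the double sum at a CM point}\label{sec:CM}

The goal of this section is to show that $F_1-F_0/27=10L(f_{3,15},4)$ at $y=y_0$. We decompose the
left-hand side into quantities attached to the corners of ideal triangles. These satisfy two kinds
of linear relations, which together determine the combination that we need.

\subsection{Angles and Hecke relations}
Let $\sigma=\sqrt{-15}$, $\omega=(1+\sigma)/2$, $\mathbb K=\mathbb Q(\sigma)$ and
$\cO=\mathbb Z[\omega]$. Thus $\omega+\bo=1$ and $\omega\bo=4$. The class number is $2$, and the
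units are $\pm1$. The primes $\fp=(2,\omega)$ and $\fq=(3,1+\omega)$ satisfy
\[
\fp\bp=(2),\qquad\fp^2=(\omega),\qquad\fq^2=(3),\qquad\bp\fq=(1+\omega).
\]
Let $\psi$ be the character of fractional ideals with $\psi((\lambda))=\lambda^2$ and
$\psi(\fq)=-3$. Then $\psi(\fp)=\omega$ and $\psi(\bp)=\bo$. The theta series
$\sum_{\fa\subset\cO}\psi(\fa)q^{\N\fa}$ is $f_{3,15}$: both forms have weight $3$, level $15$ and
character $(\frac{-15}{\cdot})$, and both begin with $q+q^2-3q^3-3q^4+5q^5-3q^6$. Put
$\Psi(\fa)=\psi(\fa)(\N\fa)^2$. Then
\[
L:=L(f_{3,15},4)=\sum_{\fa\subset\cO}\Psi(\fa)^{-1}\ne0 .
\]

For an $\cO$-lattice $\cM$ of rank two and a function $R$ of type $(4,2)$, put
\[
\cS_\cM[R]=\frac1{2L}\sum_{\fc}\Psi(\fc)\sum_{v\in\fc\cM}R(v).
\]
Here $\fc$ runs over representatives of the two ideal classes, and terms with a vanishing
denominator are omitted. The choice of representatives is immaterial, and
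$\cS_{\fa\cM}=\cS_\cM/\Psi(\fa)$. If $\cM\cap\mathbb Kv=\fb v$, then
\begin{equation}\label{eq:line}
\text{the line $\mathbb Kv$ contributes $R(v)/\Psi(\fb)$ to $\cS_\cM[R]$.}
\end{equation}

\begin{definition}
Let $\cM\subset\mathbb K^2$, and let $\fm$ be the fractional ideal generated by the determinants of
pairs of vectors in $\cM$. For pairwise independent linear forms $l_i$ on $\mathbb K^2$, put
\[
\fa_i=l_i(\cM),\qquad D_{ij}=\det(l_i,l_j),\qquad\fd_{ij}=D_{ij}\fm/(\fa_i\fa_j).
\]
Given three such forms, rescale them so that $l_1+l_2+l_3=0$, and define the \emph{angle}
\[
\an{\fd_{23};\fd_{31},\fd_{12}}:=\psi(\fa_1)\N(D_{12}\fm)\,\cS_\cM[\cT(l_1,l_2,l_3)].
\]
We write $1$ and $2$ for the ideals $\cO$ and $(2)$.\eor
\end{definition}

We must check that the three ideals determine the angle in the cases that we use. Neither changes
if $\cM$ is multiplied by an ideal. So assume that $\fa_1+\fa_2+\fa_3=\cO$; then the $\fa_i$ are
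pairwise coprime. The forms embed $\cM$ in
\[
\cM(\fa_1,\fa_2,\fa_3):=\{(z_1,z_2,z_3)\in\fa_1\times\fa_2\times\fa_3:\ z_1+z_2+z_3=0\}.
\]
If $\fe$ is the index ideal, then $(\fd_{23},\fd_{31},\fd_{12})=(\fa_1\fe,\fa_2\fe,\fa_3\fe)$. We
shall meet only two cases. Either $\fe=1$, and the two lattices coincide. Or
$\fe=\fq\nmid\fa_1\fa_2\fa_3$, and $\cM$ is the sublattice where $z_1\equiv z_2\equiv z_3\bmod\fq$.
In both cases the angle is determined. We have
\[
\an{\fa;\fb,\fc}=-\an{\fa;\fc,\fb},\qquad\overline{\an{\fa;\fb,\fc}}=\an{\bar\fa;\bar\fb,\bar\fc}.
\]

\begin{lemma}[Hecke relations]\label{lem:Hecke}
Let $\fa,\fb,\fc$ be pairwise coprime, and let $\fl\in\{\fp,\bp,\fq\}$ be prime to them. Then
\[
\frac{\an{\fl\fa;\fb,\fc}}{\psi(\fl)}+\an{\fa;\fl\fb,\fc}+\an{\fa;\fb,\fl\fc}
+\one_{\fl=\fq}\an{\fq\fa;\fq\fb,\fq\fc}=\Big(\N\fl+\frac1{\psi(\fl)}\Big)\an{\fa;\fb,\fc}.
\]
\end{lemma}

\begin{proof}
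Let $\cM=\cM(\fa,\fb,\fc)$. The indicator functions of the $\N\fl+1$ lattices strictly between
$\fl\cM$ and $\cM$ add up to $\one_\cM+\N\fl\cdot\one_{\fl\cM}$. Three of these lattices are given
by $z_j\in\fl$. For $\fl=\fq$, the fourth is given by $z_1\equiv z_2\equiv z_3$. Sum $\cT$ over
them, and multiply by $\psi(\fa)\N(\fl\fa\fb\fc)$.
\end{proof}

\subsection{Relations from ideal tetrahedra}
Given $\lambda\in\mathbb K\smallsetminus\{0,1\}$ and coprime integral ideals $\fa_1,\fa_2$, take
$\cM=\fa_1\oplus\fa_2$ and the four forms
\[
l_1=z,\qquad l_2=w,\qquad l_3=w+z,\qquad l_4=w+\lambda z
\]
in the coordinates $(z,w)$. Then $\fa_3=1$, $\fa_4=\lambda\fa_1+\fa_2$, and
\[
\fd_{12}=1,\quad\fd_{13}=\fa_2,\quad\fd_{23}=\fa_1,\quad\fd_{14}=\frac{\fa_2}{\fa_4},\quad
\fd_{24}=\frac{\lambda\fa_1}{\fa_4},\quad\fd_{34}=\frac{(\lambda-1)\fa_1\fa_2}{\fa_4}.
\]
Put
\[
\Sigma_1=\an{\fd_{34};\fd_{13},\fd_{14}}+\an{\fd_{24};\fd_{14},\fd_{12}}+\an{\fd_{23};\fd_{12},\fd_{13}},
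\]
and obtain $\Sigma_2,\Sigma_3,\Sigma_4$ from it by the permutations $(12)(34)$, $(13)(24)$,
$(14)(23)$ of the indices. Finally, put
\begin{gather*}
\fn_i=\prod_{j\ne i}\fd_{ij},\qquad
\Pi=\psi(\fd_{12}\fd_{34})+\psi(\fd_{13}\fd_{24})+\psi(\fd_{14}\fd_{23}),\qquad
\kappa=(\bar\lambda-\lambda)\N(\fd_{14}\fd_{23}),\\
\nu_i=\sum_{j\ne i}\frac2{\psi(\fd_{ij})\N\fn_j}-\frac{\Pi}{2\psi(\fn_i)\N\fn_i},\\
\theta=\big(\lambda(\lambda-1)\psi(\fa_1),\ (1-\lambda)\psi(\fa_2),\ \lambda,\ -\psi(\fa_4)\big).
\end{gather*}

\begin{proposition}[Tetrahedron relation]\label{prop:tet}
There is a number $t\in\mathbb C$ such that $\Sigma_i=\kappa\nu_i+t\theta_i$ for $i=1,2,3,4$.
\end{proposition}

\begin{proof}
For $v,v'\in\mathbb C^2$, put $[ij]=D_{ij}/(l_i(v)l_j(v))$ and $y_i=l_i(v')/l_i(v)$, so that
$y_j-y_i=[ij]\det(v,v')$. Consider
\begin{equation}\label{eq:face}
\cT_{ijk}=\big([ij]\overline{[jk]}-[jk]\overline{[ij]}\big)
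\big(y_i^2+y_j^2+y_k^2+y_iy_j+y_jy_k+y_ky_i\big).
\end{equation}
The first factor is a fixed multiple of $|\det(v,v')|^{-2}$ times the signed area of the plane
triangle $y_iy_jy_k$. The second factor is six times the mean of $Y^2$ over this triangle. By
Stokes' theorem, the integrals of $Y^2\,dY\wedge d\bar Y$ over the four triangles below add up to
zero. Hence
\begin{equation}\label{eq:cocycle}
\cT_{234}+\cT_{143}+\cT_{412}+\cT_{321}=0\qquad\text{if }(l_1l_2l_3l_4)(v)\ne0 .
\end{equation}
This identity is a quadratic form in $v'$. So it persists when $l_i(v')l_j(v')$ is replaced by
$S(l_i,l_j)$, for any symmetric bilinear form $S$. We make this replacement, and we put
$s_i=S(l_i,l_i)/\psi(\fa_i)$. The only constraint on the $s_i$ comes from quadratic interpolation,
and it reads $\sum\theta_is_i=0$.

Rescaling the forms changes neither \eqref{eq:face} nor the $s_i$. If $l_1+l_2+l_3=0$, then
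$2S(l_1,l_2)=S(l_3,l_3)-S(l_1,l_1)-S(l_2,l_2)$, and we get
$\cT_{123}=|D_{12}|^2\sum_{\rm cyc}S(l_1,l_1)\cT(l_1,l_2,l_3)$. Therefore
\[
\N\fm\cdot\cS_\cM[\cT_{123}]=\sum_{\rm cyc}s_1\an{\fd_{23};\fd_{31},\fd_{12}},
\]
and likewise for any three of the indices. Adding over the four faces in \eqref{eq:cocycle} gives
$\sum s_i\Sigma_i$.

By \eqref{eq:cocycle}, only the four lines $l_i=0$ contribute to this total. The line $l_1=0$ occurs
only in the face $234$. It is spanned by the vector $v_1$ with $l_j(v_1)=D_{1j}$, and it meets
$\cM$ in $\fb v_1$, where $\fb=\fm/\fa_1$. We apply \eqref{eq:line}. The first factor of
$\cT_{234}(v_1)$, multiplied by $\N\fm/(\N\fb)^2$, equals $\kappa/\N\fn_1$. The second factor is
$2\sum y_j^2-\frac12\sum_{j<k}(y_j-y_k)^2$, where
\[
\frac{y_j^2}{\psi(\fb)}=\frac{S(l_j,l_j)}{D_{1j}^2\psi(\fb)}=\frac{s_j}{\psi(\fd_{1j})},\qquad
\frac{(y_j-y_k)^2}{\psi(\fb)}=\frac{D_{jk}^2S(l_1,l_1)}{D_{1j}^2D_{1k}^2\psi(\fb)}
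=\frac{s_1\psi(\fd_{jk})}{\psi(\fd_{1j}\fd_{1k})}.
\]
So this line contributes
\[
\frac\kappa{\N\fn_1}\Big(\sum_{j\ne1}\frac{2s_j}{\psi(\fd_{1j})}-\frac{\Pi s_1}{2\psi(\fn_1)}\Big).
\]
The other three lines are obtained by the permutations above. These preserve $D_{12}D_{34}$ and
$D_{14}D_{23}$, and hence they preserve $\kappa$. We conclude that
$\sum s_i(\Sigma_i-\kappa\nu_i)=0$ whenever $\sum s_i\theta_i=0$.
\end{proof}

\subsection{Reduction to $L(f_{3,15},4)$}
Within this subsection, we abbreviate
\[
\begin{array}{llll}
X=\an{1;1,\fp},&Y=\an{1;1,\fq},&G=\an{1;1,2},&R=\an{1;1,2\fq},\\[2pt]
U=\an{\bp;1,\fp},&W=\an{1;\fp,\bp},&J=\an{\fq;\fp,\bp},&K=\an{\bp;\fp,\fq},\\[2pt]
A=\an{\fq;1,\fp},&B=\an{\fp;1,\fq},&C=\an{1;\fp,\fq},&H=\an{1;1,\fp\fq},\\[2pt]
P_1=\an{\fq;1,2},&P_2=\an{2;1,\fq},&P_3=\an{1;2,\fq},&H'=\an{\fq;\fq,\fp\fq},\\[2pt]
Q_1=\an{\bp\fq;1,\fp},&Q_2=\an{\fp;1,\bp\fq},&Q_3=\an{1;\fp,\bp\fq}.&
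\end{array}
\]
Note that $Y$ is real. Put $Z=\bar B-A-C$, $h=1/\omega=\bo/4$ and $\Tr\xi=\xi+\bar\xi$. We shall use
$h+\bar h=h\bar h=\frac14$, and $\Tr((a+b\omega)\sigma)=-15b$ for real $a,b$.

Lemma \ref{lem:Hecke} gives
\begin{align}
h\bar U+W+G&=(2+h)\bar X,\tag{H1}\\
hB+C+H&=(2+h)Y,\tag{H2}\\
hQ_2+Q_3+R&=(2+h)\bar H,\tag{H3}\\
\bar hQ_1-J+P_1&=(2+\bar h)A,\tag{H4}\\
\bar hP_2+\bar K+Q_2&=(2+\bar h)B,\tag{H5}\\
\bar hK+P_3+Q_3&=(2+\bar h)C,\tag{H6}\\
-\tfrac13A-C+H+H'&=\tfrac83X.\tag{H7}
\end{align}
We apply Proposition \ref{prop:tet} to the eight tetrahedra in Table \ref{tab}. Each is specified by
$\lambda$, $\fa_2=\fd_{13}$ and $\fa_1=\fd_{23}$. The other entries follow by substitution into the
definitions.

\begin{table}[ht]
\caption{Eight tetrahedra. The vector $\theta$ is given up to a scalar.}\label{tab}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|l|l}\hline
&$\lambda$&$\fd_{13},\fd_{23},\fd_{14},\fd_{24},\fd_{34}$&$(\Sigma_1,\Sigma_2,\Sigma_3,\Sigma_4)$\\\hline
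1&$-\omega/\bo$&$\fp,\bp,\bp,\fp,1$&$(W+U-\bar U)(1,1,1,1)$\\
2&$\omega/2$&$1,\bp,1,\fp,\fq$&$(0,\ J+X-\bar X,\ \bar K+\bar X-Y,\ Y-X-K)$\\
3&$\omega/2$&$\fp,\bp,1,1,\fq$&$(U-A,\ \bar A-\bar U,\ W+\bar C-C,\ B-\bar B)$\\
4&$3/2$&$\fq,\fp,\bp,\fq,1$&$(\bar Z,Z,Z,\bar Z)$\\
5&$2$&$\bp,\fq,1,\fp\fq,\fq$&$(H-\bar B-H')(0,1,0,-1)$\\
6&$3/2$&$\fq,2,1,\fq,1$&$(P_2-Y,\ Y-P_1-P_3,\ Y-P_1-P_3,\ P_2-Y)$\\
7&$3/4$&$\fq,2,2,\fq,1$&$(P_2-P_1-P_3)(1,1,1,1)$\\
8&$-\omega$&$\fp,1,1,\fp,\bp\fq$&$(X-Q_1,\ X-Q_1,\ Q_2-Q_3-X,\ Q_2-Q_3-X)$\\\hline
\end{tabular}

\medskip
\begin{tabular}{c|l|l}\hline
&$\theta$&$\kappa(\nu_1,\nu_2,\nu_3,\nu_4)$\\\hline
1&$(1,1,-1,-1)$&$\frac{13}{16}\sigma\,(1,1,1,1)$\\
2&$(6,-3,1+\bo,1+\omega)$&$-\sigma\big(\frac{13}6,\frac{103}{48},\frac{17+\omega}9,\frac{17+\bo}9\big)$\\
3&$(1+\omega,1+\bo,1,-2)$&$-\sigma\big(\frac{10+\bo}6,\frac{10+\omega}6,\frac1{48},\frac{11}6\big)$\\
4&$(\omega,2,2,\omega)$&$0$\\
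5&$(6,\bo,-2,\bo)$&$0$\\
6&$(2,1,1,2)$&$0$\\
7&$(1,1,-1,-1)$&$0$\\
8&$(1+\omega,1+\omega,-1,-1)$&$\sigma\big(\frac{2+5\bo}{12},\frac{2+5\bo}{12},\frac{47+12\bo}{48},\frac{47+12\bo}{48}\big)$\\\hline
\end{tabular}
\end{table}

\begin{proposition}[Value of the double sum]\label{prop:CM}
At $y=y_0$, we have $F_1-F_0/27=10L$.
\end{proposition}

\begin{proof}
At $y=y_0$, we have $\tau=(\omega-2)/3$, so
$(\Lambda_0,\Lambda_1,\Lambda_2)=(\fq^{-1},\cO,\fq)$. On $\Lambda_k$,
\[
(-1)^m=(1-2\cdot\one_{\fp\Lambda_k})(1-2\cdot\one_{\bp\Lambda_k}),
\]
because both sides are non-trivial characters of $\Lambda_k/2\Lambda_k$ that are trivial at $z=1$.
Since $\Psi(\fq)=-27$, the combination $F_1-F_0/27$ is a sum over the two ideal classes with the
weights $\Psi(\fc)$. The term $18\delta_1\delta_2\delta_3$ of $\Phi$ then counts as $-\frac23$ times
the term $1$. Expanding Definition \ref{def:F}, we find $F_1-F_0/27=\frac23L\cdot\Omega$, where
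\[
\Omega=\sum_{\fe\mid2}\epsilon(\fe)\big(\an{1;1,\fe}-\an{\fq;1,\fe}-3\an{1;\fq,\fe}-3\an{1;1,\fq\fe}\big)
\]
and $\epsilon(1)=\epsilon(2)=1$, $\epsilon(\fp)=\epsilon(\bp)=-1$. The term $\fe=1$ vanishes, so
\begin{equation}\label{eq:Omega}
\Omega=G-P_1-3(R-P_3)-\Tr(X-A+3C-3H).
\end{equation}
We must show that $\Omega=15$.

Rows 1, 2, 5, 6 and 7 of Table \ref{tab} give
\begin{equation}\label{eq:easy}
\begin{gathered}
W=\bar U-U+\tfrac{13}{16}\sigma,\qquad J=\bar X-X-\tfrac{155}{48}\sigma,\qquad
K=Y-X+\tfrac{42+17\bo}{36}\sigma,\\
H'=H-\bar B,\qquad P_2=Y,\qquad P_1+P_3=Y .
\end{gathered}
\end{equation}
Let $t$ be the parameter of row 3. It is purely imaginary, because $B-\bar B=-\frac{11}6\sigma-2t$.
That row and the value of $W$ give $Z-\bar Z=6t-\frac52\sigma$. Row 4 says that
$\bar Z=\frac\omega2Z$. Hence $Z=(1+\omega)(2t-\frac56\sigma)$. Put $b=(1+\omega)t/3$ and
$E=B-\omega b+\frac{11}{12}\sigma$. As $\overline{\omega b}=2b=\omega b+2t$, the number $E$ is real,
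and
\begin{equation}\label{eq:ABC}
\begin{aligned}
A&=U-3b+\tfrac{10+\bo}6\sigma,&B&=E+\omega b-\tfrac{11}{12}\sigma,\\
C&=E-U-b+\big(\tfrac{11}{12}-\bo\big)\sigma,\qquad&\bar B&=E+2b+\tfrac{11}{12}\sigma .
\end{aligned}
\end{equation}
Now (H2) gives
\begin{equation}\label{eq:H}
H=(2+h)Y-(1+h)E+U+\tfrac{59\bo-44}{48}\sigma .
\end{equation}
With $D=X-U$, relation (H7) becomes $\frac83D=2(2+h)(Y-E)+\frac{245\bo-304}{72}\sigma$. Therefore
\begin{equation}\label{eq:key}
\Tr(\omega D)=3(Y-E)+\tfrac{95}4 .
\end{equation}

Next, (H4)--(H6), \eqref{eq:easy} and \eqref{eq:ABC} give
\begin{align*}
Q_1&=(2\bo+1)A+\bo(J-P_1),\\
Q_2-Q_3&=(2+\bar h)\big[U+(1+\omega)b+\big(\bo-\tfrac{11}6\big)\sigma\big]
+\bar X-\bar hX-P_1+\tfrac{118+55\omega}{72}\sigma .
\end{align*}
Row 8 says that $X-Q_1+(1+\omega)(Q_2-Q_3-X)=\frac{50-5\bo}{16}\sigma$. On substitution, $b$ drops
out, and we are left with
\[
2\omega P_1=2\omega\bar X+\big(2-\tfrac52\omega\big)X+\big(\tfrac92\omega-2\big)U+\big(4-\tfrac{17}8\omega\big)\sigma .
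\]
That is, $P_1=\bar X+U-(1+\bar h)D+(\frac\bo2-\frac{17}{16})\sigma$. By (H1), we also have
$G=\bar X+U+(1+h)\bar D-\frac{13}{16}\sigma$. Hence
\begin{equation}\label{eq:GP}
G-P_1=\Tr\big((1+\bar h)D\big)-\tfrac{15}4 .
\end{equation}

Finally, add $h$ times (H5) to (H6), and use (H2), (H3) and $P_2=Y$. This gives
\[
R-P_3=\Tr\big((2+\bar h)H+\bar hK\big)-\tfrac92Y .
\]
So \eqref{eq:Omega} reads
\[
\Omega=G-P_1+\tfrac{27}2Y-\Tr\big(3(1+\bar h)H+3\bar hK+X-A+3C\big).
\]
By \eqref{eq:easy}--\eqref{eq:H}, the last trace equals
$\frac{33}2Y-3E+\Tr((1-3\bar h)D)+5$. As $4\bar h=\omega$, equations \eqref{eq:GP} and
\eqref{eq:key} yield
\[
\Omega=\Tr(\omega D)-3(Y-E)-\tfrac{35}4=15 .\qedhere
\]
\end{proof}

Propositions \ref{prop:mu5} and \ref{prop:CM} give $\mu_5=\frac{675\sqrt{15}}{16\pi^5}L$, which is
the first formula in Theorem \ref{thm:main}.

\section{A triple lattice sum for $\mu_6$}\label{sec:six}

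In this section, $\tau$ ranges over the upper half-plane $\mathfrak H$, and
$f=f_{4,6}=\sum a_nq^n=q-2q^2-3q^3+\cdots$. Define the following functions of $m$ modulo $6$:
\[
o=\one_{m\text{ odd}},\qquad\phi_+=o\cdot(1-3\cdot\one_{3\mid m}),\qquad
\phi_-=o\cdot\Big(\frac{-3}m\Big).
\]
Put $A=E_{2,1}[\phi_-]$, $G=E_{3,0}[\phi_-]$ and $C=E_{1,1}[\phi_+]$. For a function $\Theta$ of
polynomial growth at the cusps, with
$\Theta(\gamma\tau)=(c\tau+d)^6(c\bar\tau+d)^2\Theta(\tau)$ for $\gamma\in\Gamma_0(6)$, write
\[
\an{\Theta}=\int_{\Gamma_0(6)\backslash\mathfrak H}\Theta\,\bar f\,y^4\,dx\,dy .
\]
We compute $\an{ACG}$ twice: in \S\ref{subsec:Stokes} by Stokes' theorem, and in
\S\ref{subsec:RS} by unfolding. The Atkin--Lehner involution $W\tau=(2\tau-1)/(6\tau-2)$ will be
used in both. Since $a_2=-2$, it fixes $f$.

\subsection{A Petersson integral for $\mu_6$}\label{subsec:Stokes}
Let $\mathcal Q$ be the ideal quadrilateral with vertices $0,\frac13,\frac12,\infty$. Together with
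its mirror image in the imaginary axis, it forms a fundamental domain for $\Gamma_0(6)$. The
Hauptmodul
\[
u=9\,\frac{\eta_2^4\eta_3^8}{\eta_1^8\eta_6^4}
\]
is real on the sides of $\mathcal Q$, and it takes the values $\infty,0,1,9$ at the four vertices.
By \eqref{eq:Kro},
\[
\ell:=\log|u|=\frac{2y}{\pi}\,C .
\]

\begin{lemma}[Parametrization of $p_3$]\label{lem:p3}
Put $r=\sqrt u$ and $c_0=2\pi^3/(3\sqrt3)$. Then $c_0p_3(r)\,dr$ equals $G\,d\tau$ along the side
$(\frac12,\infty)$, and it equals $(6\tau-2)G\,d\tau$ along the side $(\frac13,\frac12)$.
\end{lemma}

\begin{proof}
We use the following facts from \cite[\S\S2--3]{BSWZ}. As a function of $u=r^2$, the quotient
$p_3(r)/r$ satisfies the same second-order linear equation on $(0,1)$ and on $(1,9)$. It is bounded
near $u=0$, and it tends to $\sqrt3/(6\pi)$ at $u=9$. On both sides of $r=1$, it is asymptotic to
$-\frac3{2\pi^2}\log|r-1|$.

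The solutions of the differential equation are the products of linear functions of $\tau$ with
$\varpi=\eta_1^6\eta_6/(\eta_2^3\eta_3^2)$. This is the classical parametrization recalled in
\cite[\S5]{SZ}, transported by $W$. The form $\varpi$ has weight one. It equals $1$ at $\infty$, and
it vanishes at neither of the cusps $\frac13$ and $\frac12$.

Write $p_3(r)/r=\frac{\sqrt3}{6\pi}\lambda(\tau)\varpi$ on each of the two sides, with $\lambda$
linear. The behaviour at $u=9$ gives $\lambda=1$ on $(\frac12,\infty)$. On $(\frac13,\frac12)$,
boundedness at $u=0$ gives $\lambda(\frac13)=0$. The quotient $\varpi/\log|u-1|$ has the same
non-zero limit along both sides at $\frac12$, so $\lambda(\frac12)=1$. Thus $\lambda=6\tau-2$ there.

Finally, $\frac1{72}\varpi\,q\,du/dq=G/(8\pi^3i)$. Indeed, both sides are modular forms of weight $3$
and character $(\frac{-3}\cdot)$ on $\Gamma_0(6)$, and both begin with $q+4q^2+9q^3$.
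\end{proof}

Let $X$ be an indeterminate. Define a real polynomial in $X$, depending on $\tau$, by
\[
\cE(X)=\frac y2\big[(\tau-X)A+(\bar\tau-X)\bar A\big].
\]
From $\nabla A=-2G$, $\bar\nabla A=-\bar A$ and \eqref{eq:nabla}, we get
$\partial_\tau(y^2A)=-iyG$ and $\partial_{\bar\tau}(yA)=\frac i2\bar A$. With
$d^c=i(\bar\partial-\partial)$, it follows that
\begin{equation}\label{eq:dE}
\partial\cE=\frac{\tau-X}{2i}\,G\,d\tau,\qquad d^c\cE=-\R\big[(\tau-X)G\,d\tau\big],
\end{equation}
where $X$ is treated as real. So $\cE$ is harmonic, as is $\ell$. We may therefore define
\[
\cD(X)=\int_{i\infty}^\tau(\cE\,d^c\ell-\ell\,d^c\cE),\qquad
\xi(X)=\cD\,d^c\cE-\ell\,\cE\,d\cE .
\]
The integral converges, since $\cE$ and $\ell$ are bounded at $i\infty$ and their differentials decay
exponentially. The $1$-form $\xi$ is closed, because $d^c\ell\wedge d^c\cE=d\ell\wedge d\cE$.

Each side of $\mathcal Q$ joins a vertex $a\in\{\infty,\frac13\}$ to a vertex $b\in\{0,\frac12\}$.
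Put
\[
\lambda_\infty(X)=1,\quad\lambda_{1/3}(X)=3X-1,\quad\lambda_0(X)=X,\quad\lambda_{1/2}(X)=2X-1 .
\]

\begin{lemma}[Boundary values]\label{lem:sides}
Along the side joining $a$ to $b$, the polynomial $\cE$ is a real multiple of $\lambda_a$, and
$d^c\cE$ and $\cD$ are real multiples of $\lambda_b$. Along the same side, the form
$(\lambda_a\lambda_bf)(\tau)\,d\tau$ is real, while $(\lambda_a^2f)(\tau)\,d\tau$ and
$(\lambda_b^2f)(\tau)\,d\tau$ are purely imaginary.
\end{lemma}

\begin{proof}
On the side, $\lambda_b(\tau)/\lambda_a(\tau)$ and $d\tau/\lambda_a(\tau)^2$ are purely imaginary.
The reflection of $\mathbb C$ that fixes $\lambda_a(\tau)$ and negates $\lambda_b(\tau)$ preserves
$\Lambda$, and it sends $m$ to $-m$ modulo $6$. As $\phi_-$ is an odd function, $\lambda_a(\tau)A$
and $\lambda_a(\tau)^3G$ are purely imaginary. With \eqref{eq:dE}, this proves the claims for $\cE$
and $d^c\cE$. The form $f$ is real on the two vertical sides, and $W$ exchanges these with the other
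two sides. So $\lambda_a(\tau)^4f$ is real, which proves the claims about $f$.

Along the sides we have $d^c\ell=0$, so $d\cD=-\ell\,d^c\cE$. Thus the value $\cD(b)$ is constant on
each side ending at $b$, and it is zero on the vertical one. It remains to show that it does not
jump across the cusp $b$. Write $\tau=\gamma\tau'$ with $\gamma\in SL_2(\mathbb Z)$ and
$\gamma\infty=b$, and put $y'=\I\tau'$. Then $\cE(b)$ is a constant multiple of
$y'\R E_{2,1}[\phi'](\tau')$ for a periodic function $\phi'$. By Poisson summation, it equals
$c_1y'+c_2/y'$ up to an exponentially small error, and harmonicity forces $c_2=0$. Likewise,
$\ell=c_3y'$ up to an exponentially small error. Indeed, $u\to1$ at $\frac12$, and
$u(-1/\tau')\sim e^{-2\pi i\tau'/6}$ by the transformation law of $\eta$. Hence
$\cE(b)\,d^c\ell-\ell\,d^c\cE(b)$ is exponentially small at the cusp, and there is no jump.
\end{proof}

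\begin{proposition}[$\mu_6$ as a Petersson integral]\label{prop:Pet}
We have $\an{ACG}=\dfrac{\pi^5}{216}L(f,2)\,\mu_6$.
\end{proposition}

\begin{proof}
We evaluate $\mathcal I=\R\int_{\mathcal Q}\xi(\bar\tau)\wedge\bar f\,d\bar\tau$ in two ways.

First, the substitution $X=\bar\tau$ commutes with $\partial$, and
$\partial\cD=-i(\cE\,\partial\ell-\ell\,\partial\cE)$. At $X=\bar\tau$, we therefore have
\[
\xi\wedge\bar f\,d\bar\tau
=d\big[(\ell\cE^2-i\cD\cE)\bar f\,d\bar\tau\big]-4\ell\,\cE\,\partial\cE\wedge\bar f\,d\bar\tau .
\]
By Lemma \ref{lem:sides}, the form in square brackets is purely imaginary along the sides. It decays
exponentially at the cusps. So it does not contribute to $\mathcal I$. Also $\cE=iy^2A$ and
$\partial\cE=yG\,d\tau$ at $X=\bar\tau$. Since $\tau\mapsto-\bar\tau$ conjugates $AG\bar f$, we get
\begin{equation}\label{eq:I1}
\mathcal I=-8\R\int_{\mathcal Q}\ell\,y^3AG\bar f\,dx\,dy=-\frac8\pi\an{ACG}.
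\end{equation}

Second, for a real polynomial $P$ of degree at most two, put
$\cF[P](\tau)=\R\int_0^\tau Pf\,d\tau$. Apply $\cF$ linearly to the polynomial-valued form $\xi$.
As $\xi$ is real and closed, $\mathcal I=-\int_{\mathcal Q}d(\cF[\xi])$. There is no boundary
contribution from the cusps: $\cF$ decays exponentially at $0$, and $\xi$ does so at the other three
vertices, where $G$ vanishes. Hence $\mathcal I=-\oint\cF[\xi]$, taken along
$0\to\frac13\to\frac12\to\infty\to0$.

On the side joining $a$ to $b$, the form $\ell\cE\,d\cE$ is a multiple of $\lambda_a^2$, and
$\cD\,d^c\cE$ is a multiple of $\lambda_b^2$. By Lemma \ref{lem:sides}, $\cF[\lambda_a^2]$ and
$\cF[\lambda_b^2]$ are constant along this side. They are zero on the two sides through $0$. It
follows that $\cF[\lambda_a^2]=0$ on all four sides. On both sides through $\frac12$, we have
\[
\cF\big[(X-\tfrac12)^2\big]=\R\int_0^{i\infty}(\tau-\tfrac12)^2f\,d\tau=\frac{L(f,2)}{4\pi^2}.
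\]
On these two sides, $d^c\cE$ is a multiple of $X-\frac12$. To find the multiple, compare leading
coefficients in \eqref{eq:dE} on $(\frac12,\infty)$, and values at $X=\frac13$ on
$(\frac13,\frac12)$. By Lemma \ref{lem:p3}, both give
\[
d^c\cE=(X-\tfrac12)\,c_0p_3(r)\,dr .
\]
The function $\cD$ is continuous at the cusp $\frac12$, where $\ell$ and $d^c\ell$ decay
exponentially. Integrating $d\cD=-2\log r\,d^c\cE$ from $r=3$, we obtain
\[
\cD=(X-\tfrac12)\,2c_0\int_r^3p_3(r')\log r'\,dr' .
\]
Now \eqref{eq:Jensen} gives
$\mathcal I=-\frac{L(f,2)}{4\pi^2}c_0^2\mu_6=-\frac{\pi^4}{27}L(f,2)\mu_6$. Compare this with
\eqref{eq:I1}.
\end{proof}

\subsection{Reduction to $L(f_{4,6},5)$}\label{subsec:RS}
Put
\[
\phi(z)=o(z)\,e^{2\pi im/3}=-\tfrac12\phi_+(z)+\tfrac{i\sqrt3}2\phi_-(z).
\]
Write $z_{12}=z_1+z_2$ and $z_{123}=z_1+z_2+z_3$, and define
\[
\Delta=\sum_{z_{12}\ne0}\frac{\phi(z_1)\phi(z_2)}{z_1z_2^2\,\bar z_1\bar z_{12}},\qquad
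\Xi=\sum_{z_{12}\ne0}\frac{\phi(z_1)\phi(z_2)\phi(z_3)}{z_1z_2^2z_3^2\,\bar z_1\bar z_{12}\bar z_{123}} .
\]
All the $z_j$ here are odd, so $z_j$ and $z_{123}$ never vanish. Both series converge absolutely, by
Lemma \ref{lem:count}. The feature that we exploit is that, for odd $z_1$ and $z_2$, the product
$\phi(z_1)\phi(z_2)$ depends only on $z_{12}$.

\begin{lemma}[Raising the double and triple sums]\label{lem:raise}
We have
\[
\nabla\Delta=-2E_{1,1}[\phi]E_{3,0}[\phi],\qquad
\nabla\Xi=-2E_{3,0}[\phi]\Delta-2E_{3,1}[o]E_{3,1}[\phi].
\]
\end{lemma}

\begin{proof}
Write $\partial_j=\partial/\partial z_j$. We use the partial fraction identity
\begin{equation}\label{eq:pf}
(\partial_1-\partial_2)\frac1{z_1z_2^2}=\frac2{z_1z_2^3}-\frac1{z_1^2z_2^2}
=\frac2{z_{12}z_2^3}+\frac{z_2^{-2}-z_1^{-2}}{z_{12}^2}.
\end{equation}

In two variables, $\nabla=\bar z_1(\partial_1-\partial_2)+\bar z_{12}\partial_2$. So the summand of
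$\nabla\Delta$ is $\phi(z_1)\phi(z_2)$ times
\[
\frac{z_2^{-2}-z_1^{-2}}{z_{12}^2\bar z_{12}}+\frac2{z_2^3}\Big(\frac1{|z_{12}|^2}-\frac1{|z_1|^2}\Big).
\]
The first term equals $(z_1-z_2)/(|z_{12}|^2z_1^2z_2^2)$. It is absolutely summable and
antisymmetric, so it contributes zero. For fixed odd $z_2$, summation over discs gives
\[
\sum_{z_1\ne-z_2}\phi(z_1)\phi(z_2)\Big(\frac1{|z_{12}|^2}-\frac1{|z_1|^2}\Big)
=c-\phi(z_2)E_{1,1}[\phi]+\frac1{|z_2|^2},
\]
where $c=E_{1,1}[(1-o)e^{2\pi im/3}]$ does not depend on $z_2$. Multiply by $2z_2^{-3}$ and sum over
odd $z_2$. The first and last terms cancel under $z_2\mapsto-z_2$. This proves the first formula.

In three variables,
$\nabla=\bar z_1(\partial_1-\partial_2)+\bar z_{12}(\partial_2-\partial_3)+\bar z_{123}\partial_3$.
So the summand of $\nabla\Xi$ is $\phi(z_1)\phi(z_2)\phi(z_3)$ times
\[
\frac1{z_3^2\bar z_{12}\bar z_{123}}\Big(\frac2{z_1z_2^3}-\frac1{z_1^2z_2^2}\Big)
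+\frac2{|z_1|^2\bar z_{123}}\Big(\frac1{z_2^2z_3^3}-\frac1{z_2^3z_3^2}\Big)
-\frac2{z_3^3}\cdot\frac1{z_1z_2^2\bar z_1\bar z_{12}} .
\]
Each of the five monomials satisfies Lemma \ref{lem:count}: the total exponent is at least $3$ on
lines, at least $5$ on planes, and $8$ on the whole space. We sum the three groups separately.

In the first group, fix $z_{12}\neq0$ and $z_3$, and sum \eqref{eq:pf} over all odd $z_2$. The two
parts vanish under $z_2\mapsto-z_2$ and $z_2\mapsto z_{12}-z_2$, respectively. The third group gives
$-2E_{3,0}[\phi]\Delta$. The second group is antisymmetric in $z_2$ and $z_3$, so its sum over all
odd triples is zero. Its sum over $z_{12}\ne0$ is therefore minus its sum over $z_2=-z_1$, namely
\[
-2\sum_{z_1,z_3}\frac{o(z_1)\phi(z_3)}{|z_1|^2\bar z_3}\Big(\frac1{z_1^2z_3^3}+\frac1{z_1^3z_3^2}\Big)
=-2E_{3,1}[o]E_{3,1}[\phi].
\]
The last step uses $E_{4,1}[o]=0$.
\end{proof}

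\begin{proposition}[Unfolding]\label{prop:RS}
We have $\an{ACG}=\dfrac3\pi L(f,2)L(f,5)$.
\end{proposition}

\begin{proof}
Put $\Upsilon=\Xi-E_{2,1}[\phi]\Delta-E_{3,1}[o]E_{2,2}[\phi]$, which has type $(5,3)$. Lemma
\ref{lem:raise} and $\nabla E_{a,b}=-aE_{a+1,b-1}$ give
\[
\nabla\Upsilon=2E_{2,1}[\phi]E_{1,1}[\phi]E_{3,0}[\phi]+3E_{4,0}[o]E_{2,2}[\phi]
=\tfrac34\big(ACG-2E_{4,0}[o]E_{2,2}[\phi_+]\big).
\]
The group $\Gamma_1(6)$ preserves $m$ modulo $6$, and $\Gamma_0(6)=\pm\Gamma_1(6)$. So
$y^5\Upsilon\bar f\,d\bar\tau$ is a $\Gamma_0(6)$-invariant form, and it decays exponentially at the
cusps. Since $y^4\nabla\Upsilon=-2i\partial_\tau(y^5\Upsilon)$, Stokes' theorem gives
$\an{\nabla\Upsilon}=0$. Thus
\begin{equation}\label{eq:reduce}
\an{ACG}=2\an{E_{4,0}[o]E_{2,2}[\phi_+]}.
\end{equation}

Let $\zeta^{(6)}$ be the Riemann zeta function without its Euler factors at $2$ and $3$. Separating
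the vectors divisible by $3$, we find
\[
E_{2,2}[\phi_+]=\Big(1-\frac1{27}\Big)E_{2,2}[o]
-3\zeta^{(6)}(4)\sum_{\substack{\gcd(m,n)=1\\m\equiv3\ (6)}}\frac1{|m\tau+n|^4}.
\]
The product $E_{4,0}[o]E_{2,2}[o]$ has level $2$. It contributes zero to \eqref{eq:reduce}, because
the trace of $f$ to $\Gamma_0(2)$ vanishes.

In the remaining integral, we substitute $W\tau$ for $\tau$. The map
$(m,n)\mapsto(2m+6n,-m-2n)$ is a bijection from the primitive pairs with $m\equiv3\bmod6$ to those
with $6\mid m$. So $y^2$ times the last sum becomes $8\mathsf E(\tau,2)$, where
\[
\mathsf E(\tau,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(6)}(\I\gamma\tau)^s .
\]
Let $E_4=1+240\sum\sigma_3(n)q^n$. By \eqref{eq:Lip},
$E_{4,0}[o]=\frac{16\pi^4}3\cdot\frac1{240}[E_4(\tau)-E_4(2\tau)]$. Its transform under $W$ is
$\frac{16\pi^4}3g$, where
\[
g=\frac{4E_4(2\tau)-\frac14E_4(\tau)}{240}=\sum_{n\ge0}b_nq^n,\qquad
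b_n=4\sigma_3(n/2)-\tfrac14\sigma_3(n)\quad(n\ge1).
\]
For large $\R s$, unfolding and a comparison of Euler products give
\begin{align*}
\int_{\Gamma_0(6)\backslash\mathfrak H}g\bar f\,\mathsf E(\tau,s)\,y^2\,dx\,dy
&=\frac{\Gamma(s+3)}{(4\pi)^{s+3}}\sum_{n\ge1}\frac{a_nb_n}{n^{s+3}}\\
&=\frac{\Gamma(s+3)}{(4\pi)^{s+3}}\Big(\frac{4a_2}{2^{s+3}}-\frac14\Big)\frac{L(f,s+3)L(f,s)}{\zeta^{(6)}(2s)} .
\end{align*}
The two outer expressions are holomorphic for $\R s>1$, so they agree at $s=2$. Therefore
\[
\an{E_{4,0}[o]E_{2,2}[\phi_+]}
=\frac{16\pi^4}3\cdot(-3)\cdot8\cdot\frac{24}{(4\pi)^5}\cdot\Big(-\frac12\Big)L(f,5)L(f,2)
=\frac3{2\pi}L(f,5)L(f,2),
\]
and \eqref{eq:reduce} completes the proof.
\end{proof}

The eta product $f$ is positive on the imaginary axis, so $L(f,2)>0$. Comparing Propositions
\ref{prop:Pet} and \ref{prop:RS}, we obtain $\mu_6=648\pi^{-6}L(f_{4,6},5)$. This finishes the proof
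of Theorem \ref{thm:main}.

\end{document}
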